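\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\one}{{\bf 1}}
\newcommand{\pf}{\medskip\noindent{\bf Proof:} }
\newcommand{\eop}{\null\hfill$\blacksquare$\bigskip}

\title{Superdiffusion in a noisy continuum model of self-propelled particles with alignment interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the planar, pressureless form of the diffusive hydrodynamics of aligning particles, driven by a random torque. This is the standard equation for a flock of constant density, and its scaling exponents are in dispute. We prove that the values $\chi=-1/4$, $\zeta=3/4$, $z=5/4$ conjectured by Chat\'e \& Solon hold as one-sided bounds. A disturbance which travels with the flock for a time $T$ spreads over a length at least $T^{3/5}$ along the motion and over an area at least $T^{7/5}$, so that both diffusion coefficients diverge. For small noise $\sigma$ we show that disturbances do travel with the flock: up to time $\sigma^{-M}$, for every $M$, if the alignment is local, and for all times if it has a weak tail. At any noise level, every moving scaling limit has $\chi\le -1/4$, with equality only at the Chat\'e--Solon values. The method combines rotation invariance with the comparison principle and uses no invariant measure. The reverse bounds remain open.
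\end{abstract}

\section{Introduction}
\label{intro}

This paper is concerned with the effect of noise on the diffusion coefficients of a flock. In the Vicsek model \cite{Vicsek}, particles of constant speed turn towards the mean direction of their neighbours. Its hydrodynamic limit was derived by Degond and Motsch \cite{DM}, and the diffusive corrections by Degond and Yang \cite{DY}. These derivations start from a mean-field equation. They leave out the fluctuations due to the finite number of neighbours, and the diffusion coefficients they produce are finite.

Toner and Tu \cite{TT95,TT98} predicted that fluctuations change this picture at large scales. In the plane, a transverse length $L$ should correspond to a longitudinal length $L^\zeta$, a time $L^z$ and angular fluctuations $L^\chi$, with non-diffusive exponents. They proposed $(\chi,\zeta,z)=(-1/5,3/5,6/5)$. The argument was later found to be incomplete when the density is conserved \cite{Toner12b}, but it was maintained for flocks of constant density, also called Malthusian flocks \cite{Toner12a}.

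Even this simplest case is unsettled. Chat\'e and Solon \cite{CS} proposed three relations which amount to
\begin{equation}
z=1+\zeta+2\chi,\qquad \chi=\zeta-1,\qquad \chi+z=1 .
\label{relations}
\end{equation}
They give $(\chi,\zeta,z)=(-1/4,3/4,5/4)$, in agreement with simulations. Chen, Jentsch, Lee, Maitra, Ramaswamy and Toner \cite{Chen} accept the first two relations, which already exclude the earlier values. They reject the third, and conclude that nothing quantitative can be said about the exponents beyond the first two. The discussion continues in Refs. \cite{CSc,CS26,GP}. All these works rest on renormalization arguments or simulations. We are not aware of a published rigorous bound on the exponents of this equation.

Our goal is to prove such bounds, with exactly the Chat\'e--Solon powers. In particular we obtain the half $\chi+z\le1$ of the disputed relation. Together with the two accepted relations, it gives $z\le5/4$, $\zeta\le3/4$ and $\chi\le-1/4$.

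Superdiffusion has been proved for several systems with conservative noise, by resolvent estimates in Refs. \cite{CKM,LQSY,Yau} and, in one dimension, by couplings in Refs. \cite{BQS,BS}. These proofs use an explicit invariant measure, which is not available here. From Refs. \cite{BQS,BS} we take the idea of combining ordered solutions, second class particles and a change of measure. Comparison arguments in expectation for spatially stationary solutions appear in Ref. \cite{DGR}. That rotations constrain the nonlinear terms is a theme of Refs. \cite{CS,Chen,TT95}. Our small noise estimate adapts velocity averaging \cite{BD,DV,LPT} and the iteration over levels of Ref. \cite{Silvestre}.

\section{Position of the problem and main results}
\label{sec_position}

The model of Refs. \cite{DM,DY} for the density $\rho$ and the mean direction $\Omega$, $|\Omega|=1$, has the form
\begin{gather*}
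\partial_t\rho+\nabla\cdot(c_1\rho\Omega)=\varepsilon R_1,\\
\rho\,(\partial_t\Omega+c_2(\Omega\cdot\nabla)\Omega)+c_3\,(\mbox{Id}-\Omega\otimes\Omega)\nabla\rho=\varepsilon R_2 .
\end{gather*}
We study a reduction of it. We work in the plane, drop the action of the density on the direction, keep from $R_2$ the term proportional to $(\mbox{Id}-\Omega\otimes\Omega)\Delta\Omega$, and add a random torque. With unit speed and $\Omega=n(\theta):=(\cos\theta,\sin\theta)$, the equation is
\begin{equation}
d\theta+n(\theta)\cdot\nabla\theta\,dt=\LL\theta\,dt+\sigma\,\psi*dW,\qquad \theta(0,\cdot)=0,\qquad x\in\R^2 .
\label{eq}
\end{equation}
Here $dW$ is space-time white noise and $\sigma>0$. The function $\psi$ is a smooth radial probability density supported in the unit disc. The alignment operator is
\[
\LL u(x)=\nu\Delta u(x)+\int J(y)\,(u(x+y)-u(x))\,dy ,
\]
where $\nu>0$, and $J\ge0$ is radial with $\int(1+|y|)J(y)\,dy<\infty$. The main case is the local one, $J=0$. Then (\ref{eq}) is equation (7) of Ref. \cite{CS}, with the noise smoothed at unit scale. The nonlinearity is not truncated, so rotation invariance is exact. As in Refs. \cite{CS,Chen}, $\theta$ is real-valued, which excludes the defects studied in Ref. \cite{BCS}.

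The linearization of (\ref{eq}) is the mass equation
\begin{equation}
\partial_t\rho+\nabla\cdot(\rho\,\Omega)=\LL\rho .
\label{mass}
\end{equation}
It describes a particle which follows the flock. Let $\Lambda$ be the L\'evy process with generator $\LL$ (a Brownian motion if $J=0$) and let $U$ have law $\psi$, with $W$, $\Lambda$, $U$ independent. The particle released at time $s$ is defined by
\begin{equation}
Z^s(t)=U+\int_s^t n\big(\theta(r,Z^s(r))\big)\,dr+\Lambda_t-\Lambda_s .
\label{tracer}
\end{equation}
The law of $Z^s(t)$ is the {\bf response function} of the flock: it is the mean change of $\theta(t,\cdot)$ caused by an infinitesimal impulse added to the noise at $(s,0)$ (see Lemma \ref{lem_basic}).

Let $t\ge2T$ and $I=[t-2T,t-T]$. We denote by $\langle\cdot\rangle$ the average over $s\in I$, and we write $Z=(Z_1,Z_2)$ for $Z^s(t)$. The widths of the response, parallel and normal to the motion, are
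\[
w_\parallel=\big\langle\E|Z_1-\E Z_1|\big\rangle,\qquad w_\bot=\big\langle\E|Z_2|\big\rangle .
\]
For $\sigma=0$ and $J=0$, both are of order $T^{1/2}$. The scaling theories predict $w_\parallel\approx T^{\zeta/z}$ and $w_\bot\approx T^{1/z}$. This is $(T^{1/2},T^{5/6})$ for Toner and Tu, and $(T^{3/5},T^{4/5})$ for Chat\'e and Solon.

\medskip
\noindent
{\bf Notation convention:} $R_a$ is the rotation of angle $a$, $x^\bot=(-x_2,x_1)$ and $e_1=(1,0)$. We write $u[\varphi]=\int u\varphi$. Positive constants $c$, $C$ may depend on $\nu$, $J$, $\psi$, but never on $\sigma$, $t$, $T$.

\medskip
The first result holds at every noise level. Its only assumption is that a fraction of the response travels with the flock.

\begin{theorem}
Let $v\in(0,1)$, $T\ge\max(1,\sigma^2)$ and $t\ge2T$. Assume that
\begin{equation}
\big\langle\PP(Z_1\ge vT)\big\rangle\ge v .
\label{ballistic}
\end{equation}
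Then, with a constant $c$ which also depends on $v$,
\begin{equation}
w_\parallel\ge c\,\sigma^{4/5}\,T^{3/5},\qquad w_\parallel\,w_\bot^3\ge c\,\sigma^2\,T^3 .
\label{main}
\end{equation}
\label{theo_spread}
\end{theorem}

The Chat\'e--Solon exponents are the only ones which saturate both bounds. The Toner--Tu exponents violate the first. Since $w_\parallel\le CT$, we also get
\[
w_\parallel w_\bot\ge c\,\sigma^{6/5}T^{7/5},\quad \max(w_\parallel,w_\bot)\ge c\,\sigma^{1/2}T^{3/4},\quad w_\bot\ge c\,\sigma^{2/3}T^{2/3}.
\]
Hence the effective diffusion coefficients $\langle\mbox{Var}\,Z_1\rangle/T$ and $\langle\mbox{Var}\,Z_2\rangle/T$ grow at least like $T^{1/5}$ and $T^{1/3}$. These bounds are not due to rare trajectories: Proposition \ref{prop_anti} gives them in probability.

Some assumption like (\ref{ballistic}) is to be expected, because strong fluctuations may suppress the effect of self-propulsion \cite{SP}. The second result removes it at small noise.

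\begin{theorem}
Assume one of the following:

\noindent
(i) $J$ is arbitrary (for instance $J=0$), $M\ge1$ is fixed and $t\le\sigma^{-M}$;

\noindent
(ii) $J(y)\ge c\,|y|^{-4}\log^7|y|$ for large $|y|$, and $t$ is arbitrary.

\noindent
There are $\sigma_0>0$ and $T_0$ such that, for $\sigma\le\sigma_0$ and $T_0\le T\le t/2$, the bounds (\ref{main}) hold. Moreover $\E\,\Omega(t,x)\cdot\Omega(t,x')\ge1/2$ for all $x,x'$, and the solution of (\ref{mass}) with $\rho(0,\cdot)=1$ has giant number fluctuations:
\begin{equation}
\mbox{\rm Var}\int_{|x|\le T}\rho(t,x)\,dx\ge c\,\sigma^2T^3 .
\label{gnf}
\end{equation}
Only $\sigma_0$ depends on $M$.
\label{theo_small}
\end{theorem}

In case (i), the choice $T=\sigma^{-M}/2$ gives $w_\parallel\ge c\,T^{3/5-4/(5M)}$ for the local equation. In case (ii), the smallest admissible tail spreads $\Lambda_T$ only over a distance $T^{1/2}\log^4T$. This tail is what maintains order for all times in our proof, but it cannot account for the powers in (\ref{main}).

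The third result concerns the field itself, under the dynamic scaling hypothesis of Family and Vicsek \cite{FV}.

\begin{definition}
The flock has a moving scaling limit with exponents $\chi\in\R$, $\zeta>0$, $z>0$ if, for some speed $c_0\ne0$ and some sequence $L\to\infty$, the fields
\[
u_L(t,x)=L^{-\chi}\,\theta\big(L^zt,\ c_0L^zt+L^\zeta x_1,\ Lx_2\big)
\]
have the following property. There is a random distribution $u$ such that $u_L[\varphi]\to u[\varphi]$ in law for all $\varphi\in C_c^\infty((0,\infty)\times\R^2)$. Its second moments are given by a locally integrable kernel $\Gamma(t,t',x-x')$, which is not zero almost everywhere and tends to $0$ as $|x-x'|\to\infty$ for fixed $t,t'$.
\label{def_scaling}
\end{definition}

\begin{theorem}
For any $\sigma>0$, the exponents of a moving scaling limit satisfy
\begin{equation}
1+\zeta+2\chi\le z,\qquad \chi\le\zeta-1,\qquad \chi+z\le1 .
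\label{ineq}
\end{equation}
Consequently $\chi\le-1/4$, and equality forces $\zeta=3/4$ and $z=5/4$.
\label{theo_exp}
\end{theorem}

We do not prove upper bounds matching (\ref{main}), nor the existence of a scaling limit. For $J=0$, we do not prove (\ref{ballistic}) for all times.

The proofs are arranged as follows. Section \ref{sec_prop} collects the comparison, symmetry and concentration properties of (\ref{eq}). Section \ref{sec_rot} contains the main argument and proves Theorems \ref{theo_spread} and \ref{theo_exp}. Section \ref{sec_small} establishes order along particle paths and deduces Theorem \ref{theo_small}.

\section{Properties of the equation and of its linearization}
\label{sec_prop}

\subsection{Preliminaries}

We have $n(\theta)\cdot\nabla\theta=\nabla\cdot A(\theta)$ with $A(\theta)=(\sin\theta,-\cos\theta)$. The process $\Lambda$ is the sum of a Brownian motion and a centered, integrable compound Poisson process. Thus $\E|\Lambda_t|=o(t)$ as $t\to\infty$. Also, $e^{t\LL}$ obeys the $L^p$--$L^q$ and gradient bounds of the heat semigroup, and it acts on functions of at most linear growth.

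Let $\theta^{a,s}$ be the solution of (\ref{eq}) which starts from the constant $a$ at time $s$, and let $\theta^a=\theta^{a,0}$. All these solutions are driven by the same noise. They are defined by $\theta^{a,s}=a+\Xi+\vartheta$, where
\[
\Xi(t)=\sigma\int_s^te^{(t-r)\LL}\psi*dW(r),\qquad
\vartheta(t)=-\int_s^t\nabla\cdot e^{(t-r)\LL}A(\theta^{a,s}(r))\,dr .
\]
The Gaussian field $\Xi$ is H\"older in time and smooth in space, and it grows at most logarithmically in $x$, as do its spatial derivatives. Since $A$ is bounded and Lipschitz, the fixed point theorem gives, for each path $\Xi$, a unique $\vartheta$ which is bounded on bounded time intervals. By parabolic regularity, $\vartheta$ is $C^1$ in time and $C^2$ in space. All these fields have moments of every order and are jointly stationary in $x$. Therefore divergences, and terms of the form $\LL(\cdot)$, vanish in expectation. In particular $\E\theta^{a,s}=a$.

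The difference $D=\theta'-\theta''$ of two solutions, whose forcings may differ by a function $F$, solves
\begin{equation}
\partial_tD+\nabla\cdot(bD)=\LL D+F,\qquad b=\int_0^1n(\theta''+\lambda D)\,d\lambda,\qquad |b|\le1 .
\label{diff}
\end{equation}
We use the following standard facts about Fokker--Planck equations with bounded drift. The solution of (\ref{diff}) is given by Duhamel's formula, with a kernel $k_b(s,y;t,x)\ge0$ of unit integral in $x$. This kernel is the transition density of $dZ=b(t,Z)\,dt+d\Lambda$. The semigroup bounds and Gronwall's lemma give, uniformly in $b$,
\begin{equation}
\int k_b(s,y;t,x)\,dy\le Ce^{C(t-s)},\qquad k_b(s,y;t,x)\le C\ \mbox{ if }t-s\ge1 .
\label{kernel}
\end{equation}

\subsection{Comparison and symmetry}

We denote by $Z^{a,s,y}$ the particle (\ref{tracer}) which follows $\theta^a$ and starts from $y+U$. For $f\in L^2(ds\,dy)$, we write $W(f)=\int\!\!\int f\,dW$.

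\begin{lemma}
(i) If $a\le a'$, then $\theta^{a,s}\le\theta^{a',s}$ and $\E|\theta^{a',s}-\theta^{a,s}|=a'-a$.

\noindent
(ii) The field $\theta^a$ has the law of $a+\theta(t,R_{-a}x)$, and $Z^{a,s,y}(t)$ has the law of $y+R_aZ^s(t)$. The pair $(\theta,Z^s)$ is invariant in law under the reflection $(\theta,x_2)\to(-\theta,-x_2)$.

\noindent
(iii) $\E\,\theta(t,x)^{2p}\le C_p\,(\sigma^2t)^p$ for all integers $p\ge1$.

\noindent
(iv) As $a\to0$, $(\theta^a-\theta)/a$ converges boundedly, on bounded time intervals, to the solution $\rho$ of (\ref{mass}) with $\rho(0,\cdot)=1$.

\noindent
(v) Let $f$ on $[0,t]\times\R^2$ and $\Phi$ on $\R^2$ be bounded with compact support. Let $\|f\|_{L^2}=1$ and $G=W(f)$. If $h\in C^1(\R)$ and $h$, $h'$ are bounded, then
\begin{equation}
\E\Big[\big(Gh(G)-h'(G)\big)\,\theta^a(t)[\Phi]\Big]
=\sigma\int\!\!\int f(s,y)\,\E\big[h(G)\,\Phi(Z^{a,s,y}(t))\big]\,dy\,ds .
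\label{ibp}
\end{equation}
\label{lem_basic}
\end{lemma}

\pf Statement (i) follows from $k_b\ge0$ and $\E\theta^{a,s}=a$. Statement (ii) follows from uniqueness, the identity $n(\theta+a)=R_an(\theta)$, and the invariance of $\LL$, $\psi$ and the law of $W$ under isometries. For (iii) we apply It\^o's formula to $S(\theta)=\theta^{2p}$. By convexity $S'(\theta)\LL\theta\le\LL S(\theta)$, and $S'(\theta)\nabla\cdot A(\theta)$ is a divergence. Hence $\frac{d}{dt}\E\theta^{2p}\le C_p\sigma^2\E\theta^{2p-2}$, and we conclude by induction.

The quotient in (iv) solves (\ref{diff}) with initial value $1$, so it is bounded by (\ref{kernel}). Then $b\to n(\theta)$ uniformly, and Gronwall's lemma gives the convergence. In the same way, if $dW$ is shifted by $\lambda f$, the difference quotients of $\theta^a(t)[\Phi]$ converge boundedly to
\[
\sigma\int\!\!\int\!\!\int(\psi*f)(s,y)\,k_{n(\theta^a)}(s,y;t,x)\,\Phi(x)\,dx\,dy\,ds .
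\]
The shift changes $G$ into $G+\lambda$. Differentiating the Cameron--Martin formula for $h(G)\,\theta^a(t)[\Phi]$ at $\lambda=0$ gives (\ref{ibp}). \eop

\begin{lemma}
Let $D$ be the difference of two of the solutions $\theta^{a,s}$, at times when both are defined. Then
\begin{equation}
\partial_tD_++\nabla\cdot(bD_+)-\LL D_+=-\mu,\qquad \mu\ge\min(J*D_+,J*D_-)\ge0,
\label{kato}
\end{equation}
where $\mu$ is a random measure. Its expected mass per unit area between times $t_1$ and $t_2$ is $\E D_+(t_1)-\E D_+(t_2)$. In particular $\E D_+$ is non-increasing.
\label{lem_kato}
\end{lemma}

\pf We multiply (\ref{diff}) by $\one_{D>0}$. For the Laplacian we use Kato's inequality $\one_{D>0}\Delta D\le\Delta D_+$. For the integral term we use
\[
\one_{D>0}\,J*D=J*D_+-\one_{D\le0}\,J*D_+-\one_{D>0}\,J*D_- .
\]
This gives (\ref{kato}), since a non-negative distribution is a measure. The rest follows by taking expectations. \eop

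\subsection{Concentration of spatial averages}

The next lemma says that transport cannot make a spatial average fluctuate more than the noise injected in the same area.

\begin{lemma}
Let $g$ be non-decreasing and $1$-Lipschitz. Let $\varphi\le\ell^{-2}$ be a probability density with finite first moment, and let $F=g(\theta^a(t))[\varphi]$. Then
\[
\PP(|F-\E F|>r)\le C\exp\Big(-\frac{c\,r^2\ell^2}{\sigma^2t}\Big),\qquad r>0 .
\]
\label{lem_conc}
\end{lemma}

\pf Let $R\ge1$ and $\kappa=R/(4\ell\sqrt t)$. Let $F^\kappa$ be the value of $F$ when the constant torque $\sigma\kappa$ is added to (\ref{eq}). This torque increases the solution, and raises its mean by $\sigma\kappa t$. Thus $F^\kappa\ge F$ and $\E(F^\kappa-F)\le\sigma\kappa t$. If $m$ is a median of $F$, the event ${\mathcal A}=\{F^\kappa\le m+4\sigma\kappa t\}$ has probability at least $1/4$.

Take a noise in ${\mathcal A}$ and shift it by $f$, with $\|f\|_{L^2}\le R$. We have $f\le\kappa+f^2/(4\kappa)$. By (\ref{diff}), the shifted solution exceeds the solution with torque $\sigma\kappa$ by at most a non-negative function of integral at most $\sigma R^2/(4\kappa)$. For the shifted noise we therefore have
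\[
F\le m+4\sigma\kappa t+\frac{\sigma R^2}{4\kappa\ell^2}=m+\frac{2R\sigma\sqrt t}{\ell} .
\]
Borell's inequality \cite{Borell} states that the set of these shifted noises has inner probability at least ${\mathcal N}({\mathcal N}^{-1}(\PP({\mathcal A}))+R)$, where ${\mathcal N}$ is the normal distribution function. This is at least $1-e^{-(R-1)^2/2}$. The lower tail is treated with the torque $-\sigma\kappa$. Integrating the two tails gives $|m-\E F|\le C\sigma\sqrt t/\ell$, and the lemma follows. \eop

\section{The rotation argument}
\label{sec_rot}

\subsection{Setting up the argument}

Suppose that the response stays in a box of sides $X$ and $Y$ during a time $T$. The noise collected by this box changes its mean angle by about $\sigma(T/XY)^{1/2}$. The solution $\theta^a$ has the same response, rotated by $a$. If the rotation moves the box off itself, $\theta^a$ does not feel this noise. Yet $\theta^a$ and $\theta$ differ by exactly $a$ in the mean. Hence $a\gtrsim\sigma(T/XY)^{1/2}$. The following lemma makes this precise. In this subsection and in Proposition \ref{prop_anti}, the constants are absolute.

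\begin{lemma}
Let $Q=[-X,X]\times[-Y,Y]$ and $a_0>0$. Let $p_s\in\R^2$ be measurable in $s\in I$. Assume that $p_s+3Q$ is disjoint from its image under $R_a$, for all $s\in I$ and all $a\in[a_0,1]$. Then
\[
\big\langle\PP(Z\in p_s+Q)\big\rangle\le C\,\epsilon^{1/4},\qquad
\epsilon:=a_0\Big(1+\frac{XY}{\sigma^2T}\Big)^{1/2}.
\]
\label{lem_key}
\end{lemma}

\pf We may assume $\epsilon\le1$. We apply (\ref{ibp}) with
\[
f(s,y)=\frac{\one_I(s)\,\one_Q(y+p_s)}{(T|Q|)^{1/2}},\qquad \Phi=\one_{2Q},\qquad h(G)=(1+G^2)^{-1/2}.
\]
Let $S(a)$ be the common value of the two sides, divided by $\sigma(T|Q|)^{1/2}$. Thus $S(a)$ is the average of $\E[h(G)\Phi(Z^{a,s,y}(t))]$ over $s\in I$ and $y\in-p_s+Q$. We estimate it in three ways.

First, $|Gh-h'|\le2$. By Lemma \ref{lem_basic} (i) and the left-hand side of (\ref{ibp}),
\begin{equation}
|S(a)-S(0)|\le\frac{8\,a\,|Q|}{\sigma(T|Q|)^{1/2}}=16\,a\Big(\frac{XY}{\sigma^2T}\Big)^{1/2},\qquad a\ge0 .
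\label{S1}
\end{equation}

Second, let ${\mathcal E}$ be the event $Z^{0,s,y}(t)-y\in p_s+Q$. It implies $Z^{0,s,y}(t)\in2Q$. By the Cauchy--Schwarz inequality,
\[
\PP({\mathcal E})^2\le\E[h(G)\one_{\mathcal E}]\ \E[1/h(G)]\le\sqrt2\ \E[h(G)\one_{\mathcal E}] .
\]
Averaging, and using Jensen's inequality, we find
\begin{equation}
\big\langle\PP(Z\in p_s+Q)\big\rangle^2\le\sqrt2\,S(0).
\label{S2}
\end{equation}

Third, $Z^{a,s,y}(t)\in2Q$ implies $Z^{a,s,y}(t)-y\in p_s+3Q$. Since $h\le1$, Lemma \ref{lem_basic} (ii) gives
\begin{equation}
S(a)\le\big\langle\PP\big(Z\in R_{-a}(p_s+3Q)\big)\big\rangle .
\label{S3}
\end{equation}

Let $N=\lfloor\epsilon^{-1/2}\rfloor$, so that $Na_0\le1$. For each $s$, the sets $R_{-ja_0}(p_s+3Q)$, $1\le j\le N$, are disjoint. By (\ref{S3}), $S(ja_0)\le1/N$ for some $j\le N$. Then (\ref{S1}) gives $S(0)\le1/N+16N\epsilon\le18\,\epsilon^{1/2}$, and (\ref{S2}) concludes. \eop

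The assumption is easy to check. If $x$ and $R_ax$ both lie in $p_s+3Q$, so does their midpoint $\bar x$, and $R_ax-x=2\tan(a/2)\,\bar x^\bot$. For $0<a\le1$ this yields
\begin{equation}
a\,|\bar x_1|\le6Y\quad\mbox{ and }\quad a\,|\bar x_2|\le6X .
\label{geom}
\end{equation}

\subsection{Spreading of the response}

\begin{proposition}
Let $v,X,Y,T>0$ and $t\ge2T$. Let $m_s\in\R$ be measurable in $s$, and let ${\mathcal E}_s=\{Z_1\ge vT,\ |Z_1-m_s|\le X\}$. Then
\begin{equation}
\big\langle\PP({\mathcal E}_s)\big\rangle\le C\Big(\frac X{vT}+\frac{X^{5/2}}{\sigma^2v^{1/2}T^{3/2}}\Big)^{1/8}.
\label{strip}
\end{equation}
If $X\le vT/6$, we also have
\begin{equation}
\big\langle\PP({\mathcal E}_s,\ |Z_2|\le Y)\big\rangle\le C\Big(\frac{Y^2}{v^2T^2}+\frac{XY^3}{\sigma^2v^2T^3}\Big)^{1/8}.
\label{box}
\end{equation}
\label{prop_anti}
\end{proposition}

\pf We may assume $X\le vT/6$, since (\ref{strip}) is trivial otherwise. Replacing $m_s$ by $\max(m_s,vT)$ enlarges ${\mathcal E}_s$, so we may also assume $m_s\ge vT$.

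For (\ref{box}), take $p_s=(m_s,0)$. On $p_s+3Q$ we have $x_1\ge vT/2$. By the first inequality in (\ref{geom}), Lemma \ref{lem_key} applies with $a_0=13Y/(vT)$.

For (\ref{strip}), call $\beta$ the expression in parentheses, and let $y_j=(3/2)^j(XvT)^{1/2}$. By (\ref{box}), the part $|Z_2|\le y_0$ contributes at most $C\beta^{1/8}$. For the part $\pm Z_2\in[y_j,y_{j+1}]$, take $p_s=(m_s,\pm5y_j/4)$ and $Y=y_j/4$. On $p_s+3Q$ we now have $|x_2|\ge y_j/2$. By the second inequality in (\ref{geom}), Lemma \ref{lem_key} applies with $a_0=13X/y_j$, and
\[
\epsilon^2\le C\Big(\frac{X^2}{y_j^2}+\frac{X^3}{\sigma^2Ty_j}\Big)\le C\,(2/3)^j\beta .
\]
Summing over $j\ge0$ gives (\ref{strip}). \eop

\noindent
{\bf Proof of Theorem \ref{theo_spread}:} Let $X=4w_\parallel/v$, $Y=4w_\bot/v$ and $m_s=\E Z_1$. The widths are positive because $Z$ has a density. By (\ref{ballistic}) and Markov's inequality,
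\[
\big\langle\PP({\mathcal E}_s,\ |Z_2|\le Y)\big\rangle\ge v/2 .
\]
Hence (\ref{strip}) gives $X\ge c\min(T,\sigma^{4/5}T^{3/5})$. Since $T\ge\sigma^2$, this is the first bound of (\ref{main}), and it implies $X\ge c\sigma^2$.

By (\ref{tracer}), $X\le CT$. So $[m_s-X,m_s+X]$ is covered by a bounded number of intervals of half-length $\min(X,vT/6)$. Applying (\ref{box}) to each of them, we find
\[
\frac{Y^2}{T^2}+\frac{XY^3}{\sigma^2T^3}\ge c .
\]
Thus either $XY^3\ge c\sigma^2T^3$, or $Y\ge cT$. In the second case the same bound follows from $X\ge c\sigma^2$. \eop

\subsection{Scaling exponents}

\noindent
{\bf Proof of Theorem \ref{theo_exp}:} We apply Lemma \ref{lem_conc}, with $g(\theta)=\theta$, to the positive and negative parts of $\varphi(t,\cdot)$, and integrate in time. This gives
\[
\E|u_L[\varphi]|\le C_\varphi\,\sigma\,L^{-\chi+(z-1-\zeta)/2}.
\]
The limit is not zero, so the first inequality of (\ref{ineq}) holds.

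Let $\kappa=\max(1-\zeta,\,z-1,\,\zeta-1)\ge0$. The other two inequalities follow from $\chi\le-\kappa$. If $\kappa=0$, then $\zeta=1$ and $z\le1$, and this is a consequence of the first inequality. Suppose then that $\kappa>0$ and $\chi>-\kappa$.

Fix an integer $\lambda\ge1$ and let $a=\lambda L^{-\kappa}$. Let $u_L^a$ be defined like $u_L$, with $\theta^a-a$ in place of $\theta$. By Lemma \ref{lem_basic} (i),
\begin{equation}
\E\big|u^a_L[\varphi]-u_L[\varphi]\big|\le2\,aL^{-\chi}\|\varphi\|_{L^1}\longrightarrow0 .
\label{close}
\end{equation}
By Lemma \ref{lem_basic} (ii), $u_L^a$ has the law of $u_L\circ\gamma_L$, where $\gamma_L(t,x)=(t,x')$ is the volume preserving map
\begin{align*}
x_1'&=x_1\cos a+L^{1-\zeta}x_2\sin a-c_0L^{z-\zeta}\,t\,(1-\cos a),\\
x_2'&=x_2\cos a-L^{\zeta-1}x_1\sin a-c_0L^{z-1}\,t\sin a .
\end{align*}
Let $\alpha_1,\alpha_2,\alpha_3\in\{0,1\}$ indicate which of $1-\zeta$, $z-1$, $\zeta-1$ equal $\kappa$. They are not all zero. The maps $\gamma_L$ converge to the map $\gamma^\lambda$ given by
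\[
x_1'=x_1+\lambda\alpha_1x_2-\tfrac12c_0\lambda^2\alpha_1\alpha_2\,t,\qquad
x_2'=x_2-\lambda(\alpha_3x_1+c_0\alpha_2\,t).
\]

On test functions supported in a fixed compact set, the linear maps $\varphi\mapsto u_L[\varphi]$ are continuous, and pointwise bounded in probability. By the Banach--Steinhaus theorem they are equicontinuous for convergence in probability. Hence $u_L[\varphi\circ\gamma_L^{-1}]$ converges in law to $u[\varphi\circ(\gamma^\lambda)^{-1}]$. By (\ref{close}), this variable has the law of $u[\varphi]$. By polarization, $\Gamma$ takes the same value at a pair of points and at its image under $\gamma^\lambda$, for almost every pair and all integers $\lambda\ge1$.

Since $c_0\ne0$, for almost every pair the spatial distance between the two images tends to infinity with $\lambda$. Their times do not change. Thus $\Gamma=0$ almost everywhere, which is a contradiction.

Finally, the sum of the three inequalities (\ref{ineq}) is $4\chi\le-1$. If equality holds, all three are equalities. \eop

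\section{Order at small noise}
\label{sec_small}

\subsection{Preliminary lemma}

The flow is compressible, so particles could gather in the rare places where $\theta$ is large. We therefore need order along their paths as well as at fixed points.

\begin{proposition}
Let $\epsilon_0>0$. In both cases of Theorem \ref{theo_small}, if $\sigma$ is small enough, we have for all admissible $t$, all $x$ and all $s\le t-1$:
\[
\PP(|\theta(t,x)|>\epsilon_0)\le\epsilon_0,\qquad \PP(|\theta(t,Z^s(t))|>\epsilon_0)\le\epsilon_0 .
\]
\label{prop_order}
\end{proposition}

The passage from points to paths uses the following lemma.

\begin{lemma}
Let $1\le\tau\le t$. Let ${\mathcal B}\subset\R^2$ be a random set which depends only on the noise in $[t-\tau,t]$, with $\PP(x\in{\mathcal B})\le p$ for all $x$. Then $\PP(Z^s(t)\in{\mathcal B})\le C(\tau^2p)^{1/3}$ for all $s\le t-1$.
\label{lem_sample}
\end{lemma}

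\pf Let $s'=\max(s,t-\tau)$. The point $Z^s(s')$ is independent of ${\mathcal B}$, and $\PP(|Z^s(t)-Z^s(s')|>R)\le C\tau/R$. Given $W$ and $Z^s(s')$, the density of $Z^s(t)$ is at most $C$, by (\ref{kernel}). Hence $\PP(Z^s(t)\in{\mathcal B})\le C\tau/R+CR^2p$. We choose $R=(\tau/p)^{1/3}$. \eop

\subsection{Polynomial times}

We call a quantity {\bf negligible} if it is $O(\sigma^N)$ as $\sigma\to0$, for every $N$. Case (i) of Proposition \ref{prop_order} follows from the next lemma and from Lemma \ref{lem_sample} with $\tau=t$.

\begin{lemma}
For each integer $M\ge1$ there is $\gamma\in(0,1/4]$ such that $\sup_{t\le\sigma^{-M}}\PP(|\theta(t,0)|>\sigma^\gamma)$ is negligible.
\label{lem_poly}
\end{lemma}

\pf For $M=1$, this is Lemma \ref{lem_basic} (iii), with $\gamma=1/4$. Assume the statement for $M$ and $\gamma$. We set
\[
\tau=\sigma^{-M},\quad \epsilon=\sigma^\gamma,\quad \delta=\epsilon^{1/20},\quad V=(\sigma\tau)^{1/2}\ge1,\quad \ell=V/\delta^2 .
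\]
Let $t\in[\tau,\tau/\sigma]$. All estimates below are uniform in $t$. For $s\in[0,\tau]$, let
\[
u(s)=\theta(t-\tau+s),\qquad w^a(s)=\theta^{a,t-\tau}(t-\tau+s).
\]
At any point $(s,x)$, the event $|w^a-a|>\epsilon$ has negligible probability, by the induction hypothesis and symmetry. So has the event $|u|>V/\delta$, by Lemma \ref{lem_basic} (iii). Every moment which occurs below is bounded by a power of $1/\sigma$. These events thus give negligible contributions to expectations, and we do not write such terms.

Define $\Pi(\beta,s_0)=\int_{s_0}^\tau\PP(u(s,0)>\beta)\,ds$. Fix an integer $N$ and let $h=\tau/(4N)$. We claim that, for $\delta\le\beta\le1$ and $0\le s_0\le\tau/2$,
\begin{equation}
\Pi(\beta+2\delta,\,s_0+2h)\le C_N\,\delta\,\Pi(\beta,s_0)+\mbox{negligible}.
\label{step}
\end{equation}
We prove this in three steps, writing $\Pi$ for $\Pi(\beta,s_0)$.

\medskip
\noindent
{\it Step 1: thin layers.} Let $K=\lfloor1/\delta\rfloor$. For $1\le j\le K$, let $a_j=\beta+\epsilon+j\delta^2$, $a_j'=a_j+10\epsilon$, $n_j=n(a_j)$, and
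\[
g_j=\frac{(u-w^{a_j})_+-(u-w^{a_j'})_+}{10\epsilon},\qquad \bar g=\frac1K\sum_jg_j .
\]
The numerator of $g_j$ is the length of the interval $[w^{a_j},w^{a_j'}]\cap(-\infty,u]$. Its flux in (\ref{kato}) is the integral of $n$ over this interval. Therefore
\begin{equation}
(\partial_s+n_j\cdot\nabla-\LL)\,g_j=\nabla\cdot E_j+\mu_j ,
\label{layer}
\end{equation}
where $|E_j|\le2g_j$ and $10\epsilon\mu_j$ is the difference of two measures from Lemma \ref{lem_kato}. At a point where the $2K$ functions $w^a$ are within $\epsilon$ of their levels, we have, for small $\sigma$,
\begin{equation}
0.8\ \one_{u>\beta+2\delta}\le g_j\le1.2\ \one_{u>\beta},\qquad |E_j|\le11\epsilon\,g_j .
\label{sandwich}
\end{equation}

\medskip
\noindent
{\it Step 2: long waves.} Let $\varphi$ be the centered Gaussian density of covariance $\ell^2\,\mbox{Id}$, and let $HF=F-\varphi*F$. We have $\one_{u>\beta}\le g(u):=\min(1,u_+/\delta)$, and $\E g(u)\le1/2$ by reflection symmetry. We apply Lemma \ref{lem_conc} to $\delta g$. Since $\sigma^2t\le V^2$, it gives
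\[
\PP(\varphi*g(u)>0.55)\le Ce^{-c/\delta^2}.
\]
By (\ref{sandwich}), $\varphi*\bar g\le0.7$ at any given point, outside an event of negligible probability. Up to such an event,
\begin{equation}
u>\beta+2\delta\quad\Longrightarrow\quad H\bar g\ge0.1 .
\label{high}
\end{equation}

\medskip
\noindent
{\it Step 3: short waves.} For fields which are stationary in $x$, extended by zero outside $s\in[0,\tau]$, we set $\|F\|_p^p=\int\E|F(s,0)|^p\,ds$. For measures, $\|\cdot\|_1$ is the expected total variation per unit area. Translations are isometries of these norms. So integrable convolution kernels act boundedly and, by the spectral theorem, Fourier multipliers obey the Plancherel bound in $\|\cdot\|_2$.

Let $\eta(s)$ be $0$ before $s_0+h$, $1$ after $s_0+2h$, and affine in between. By (\ref{sandwich}),
\begin{equation}
\|\eta g_j\|_2^2\le C\Pi,\qquad \|\eta E_j\|_2^2\le C\epsilon^2\Pi,\qquad \|\eta'g_j\|_1\le C\Pi/h .
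\label{src1}
\end{equation}
For $a=a_j$ or $a_j'$, the function $\E(u-w^a)_+$ is non-increasing and at most $(V/\delta)\,\PP(u>\beta)$. Its value at $s_0+h$ is at most its average over $[s_0,s_0+h]$. Hence Lemma \ref{lem_kato} gives
\begin{equation}
\|\eta\mu_j\|_1\le\frac{CV}{\epsilon\,\delta\,h}\,\Pi .
\label{src2}
\end{equation}

Let $\kappa=\delta^5$. We multiply (\ref{layer}) by $\eta$ and add $\kappa|\nabla|(\eta g_j)$ to both sides. For $s\le\tau$, Duhamel's formula gives
\begin{equation}
H(\eta g_j)=HS_j\,\kappa|\nabla|(\eta g_j)+HS_j\,\nabla\cdot(\eta E_j)+HS_j(\eta\mu_j+\eta'g_j),
\label{duhamel}
\end{equation}
where $S_jF(s)=\int_0^\infty e^{r(\LL-n_j\cdot\nabla-\kappa|\nabla|)}F(s-r)\,dr$. This identity is first obtained after mollification in $x$, and the bounds below allow us to remove the mollifier. The symbol of $H$ lies in $[0,1]$ and vanishes at $k=0$. The symbol of $-\LL$ is non-negative, so that of $S_j$ satisfies
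\[
|\hat S_j(\omega,k)|^2\le\big((\omega+n_j\cdot k)^2+\kappa^2|k|^2\big)^{-1}.
\]
We average (\ref{duhamel}) over $j$ and call the three terms $F_1$, $F_2$, $F_3$.

The points $n_j$ lie on the unit circle, at mutual distances at least $\delta^2/2$. Any three of them form a triangle whose heights are at least $\delta^4/8$. For given $(\omega,k)$, at most two indices can thus satisfy $|\omega+n_j\cdot k|<\delta^4|k|/16$. It follows that
\[
\sum_j\kappa^2|k|^2|\hat S_j|^2\le2+256K\delta^2\le C .
\]
By the Cauchy--Schwarz inequality in $j$ and by (\ref{src1}),
\[
\|F_1\|_2^2\le\frac C{K^2}\sum_j\|\eta g_j\|_2^2\le C\delta\,\Pi,\qquad
\|F_2\|_2^2\le\frac{C\epsilon^2}{\kappa^2}\,\Pi\le C\delta\,\Pi .
\]

The kernel $P_r$ of $e^{-r|\nabla|}$ is the Poisson kernel. Since $\varphi$ is even, Taylor's formula gives $\|HP_r\|_{L^1}\le C\min(1,\ell^2/r^2)$. The other factors in $S_j$ are convolutions with probability measures. So the space-time kernel of $HS_j$ has $L^1$ norm at most $C\ell/\kappa$. By (\ref{src1}) and (\ref{src2}),
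\[
\|F_3\|_1\le\frac{C\ell\,V}{\kappa\,\epsilon\,\delta\,h}\,\Pi\le\frac{CN\sigma}{\epsilon\,\delta^8}\,\Pi\le CN\delta\,\Pi ,
\]
where we used $\gamma\le1/4$. For $s\ge s_0+2h$ we have $H\bar g=F_1+F_2+F_3$. Claim (\ref{step}) now follows from (\ref{high}) and Markov's inequality.

\medskip
\noindent
{\it End of the induction.} Starting from $\beta=\delta$ and $s_0=0$, we apply (\ref{step}) $N$ times. For small $\sigma$ we have $(2N+1)\delta\le\delta^{1/2}$, and so
\[
\Pi(\delta^{1/2},\tau/2)\le(C_N\delta)^N\tau+\mbox{negligible}.
\]
As $N$ is arbitrary, the left-hand side is negligible. Let $a=\delta^{1/2}+\epsilon$. The average of $\E(u-w^a)_+$ over $[\tau/2,\tau]$ is then negligible. By monotonicity, so is its value at $\tau$. Hence $\PP(\theta(t,0)>\delta^{1/2}+3\epsilon)$ is negligible. By reflection symmetry, the lemma holds for $M+1$ with the exponent $\gamma/50$. \eop

\subsection{All times}

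We now assume the lower bound on $J$ of case (ii), and $\sigma\le1$. We fix $t$ and write $\Theta^a_\tau=\theta^{a,t-\tau}(t,\cdot)$ for $\tau\le t$. This field depends only on the noise in $[t-\tau,t]$. The next lemma shows that a small increase of the initial level dominates a doubling of the age.

\begin{lemma}
Let $\eta(\tau)=(\log\tau)^{-3/2}$. For $\tau$ large enough, independently of $\sigma$, $a$, $t$, and for $\tau\le\tau'\le\min(2\tau,t)$, we have
\[
\E\big(\Theta^a_{\tau'}-\Theta^{a+\eta(\tau)}_\tau\big)_+\le\tau^{-4}.
\]
\label{lem_double}
\end{lemma}

\pf On $[t-\tau,t]$, let $D=\theta^{a,t-\tau'}-\theta^{a+\eta(\tau),t-\tau}$. Let $\ell^2=\tau\log^5\tau$, and let $\varphi$ be the uniform probability density on the annulus $\ell\le|y|\le2\ell$. By assumption $J\ge\lambda\varphi$, with $\lambda=c\,\tau^{-1}\log^2\tau$. We also have
\[
\min(\varphi*D_+,\varphi*D_-)=\varphi*D_+-(\varphi*D)_+ .
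\]
Lemma \ref{lem_kato} therefore gives, in the sense of distributions,
\[
\frac d{dt}\,\E D_+\le-\lambda\,\E D_++\lambda\,\E(\varphi*D)_+ .
\]
The mean of $\varphi*D$ is $-\eta(\tau)$, and $\eta(\tau)^2\ell^2/\tau=\log^2\tau$. Applying Lemma \ref{lem_conc} to the two solutions, we get $\E(\varphi*D)_+\le Ce^{-c\log^2\tau}$. Initially $\E D_+\le C\tau^{1/2}$, by Lemma \ref{lem_basic} (iii). Thus $\E D_+(t)\le C\tau^{1/2}e^{-c\log^2\tau}$. \eop

\noindent
{\bf Proof of Proposition \ref{prop_order} in case (ii):} Let $\tau_0$ be large, and suppose first that $t>\tau_0$. Let $\tau_j=\min(2^j\tau_0,t)$, and let $m$ be the first index with $\tau_m=t$. We set $a_m=0$ and $a_j=a_{j+1}+\eta(\tau_j)$. Then
\[
\theta(t,\cdot)\le\Theta^{a_0}_{\tau_0}+\sum_{j<m}D_j,\qquad D_j=\big(\Theta^{a_{j+1}}_{\tau_{j+1}}-\Theta^{a_j}_{\tau_j}\big)_+ .
\]
The set $\{D_j>1/\tau_j\}$ depends only on the noise in $[t-\tau_{j+1},t]$. By Lemma \ref{lem_double}, it contains a given point with probability at most $\tau_j^{-3}$. By Lemma \ref{lem_sample}, it contains $Z^s(t)$ with probability at most $C\tau_j^{-1/3}$.

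We fix $\tau_0$ so large that, for all $t$, the sum of these probabilities is at most $\epsilon_0/4$ and $a_0+\sum_j1/\tau_j\le\epsilon_0/2$. This is possible because $\sum_j\eta(2^j\tau_0)\to0$ as $\tau_0\to\infty$. Next, the set $\{\Theta^{a_0}_{\tau_0}>a_0+\epsilon_0/2\}$ contains a given point with probability at most $C\sigma^2\tau_0/\epsilon_0^2$. For small $\sigma$, this probability and, by Lemma \ref{lem_sample}, the corresponding one for $Z^s(t)$ are at most $\epsilon_0/4$.

So the probability that $\theta>\epsilon_0$, at $x$ or at $Z^s(t)$, is at most $\epsilon_0/2$. Reflection symmetry gives the same bound for $\theta<-\epsilon_0$. If $t\le\tau_0$, the last estimate applies directly to $\Theta^0_t$. \eop

\subsection{Proof of Theorem \ref{theo_small}}

Let $\epsilon_0\le1/32$ be an absolute constant, to be fixed below. By Proposition \ref{prop_order}, $\E|\Omega-e_1|\le3\epsilon_0$ at any point. This gives $\E\,\Omega(t,x)\cdot\Omega(t,x')\ge1-6\epsilon_0\ge1/2$. The same bound on $\E|\Omega-e_1|$ holds along the particle after time $s+1$. Hence, by (\ref{tracer}), for $s\in I$ and $T\ge T_0$,
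\[
\E|Z-(t-s)e_1|\le3+3\epsilon_0(t-s)+\E|\Lambda_{t-s}|\le8\epsilon_0T .
\]
Consequently
\begin{equation}
\PP\big(|Z-(t-s)e_1|>T/2\big)\le16\epsilon_0 .
\label{lln}
\end{equation}
This implies (\ref{ballistic}) with $v=1/2$, and Theorem \ref{theo_spread} gives (\ref{main}).

It remains to prove (\ref{gnf}). Fix $F\in C_c^\infty(\R^2)$ with $F(y)=-y_2$ for $|y|\le2$. Let $\Phi=\one_{|x|\le T}$ and
\[
f(s,y)=\kappa\,\one_I(s)\,F\Big(\frac{y+(t-s)e_1}T\Big),\qquad \kappa=\frac{T^{-3/2}}{\|F\|_{L^2}} .
\]
Let $K_s(x)=\int f(s,y)\Phi(y+x)\,dy$. We have $K_s(x)=\pi\kappa Tx_2$ for $|x-(t-s)e_1|\le T$. Moreover $|x|\,|\nabla K_s(x)|\le C_0\kappa T^2$ everywhere, with $C_0$ absolute. Formula (\ref{ibp}) with $h=1$ reads
\[
\E\big[G\,\theta^a(t)[\Phi]\big]=\sigma\int_I\E K_s(R_aZ)\,ds .
\]
We differentiate at $a=0$, using Lemma \ref{lem_basic} (iv). By (\ref{lln}),
\[
\E\big[G\,\rho(t)[\Phi]\big]=\sigma\int_I\E\big[\nabla K_s(Z)\cdot Z^\bot\big]\,ds
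\ge\sigma\kappa T^3\Big(\frac\pi2(1-16\epsilon_0)-16C_0\epsilon_0\Big).
\]
We fix $\epsilon_0$ so that the last factor is at least $1$. Since $G$ is centered with unit variance, the Cauchy--Schwarz inequality gives $\mbox{Var}\,\rho(t)[\Phi]\ge\sigma^2\kappa^2T^6=c\,\sigma^2T^3$. \eop

\section{Conclusion}

We have shown that noise makes the diffusion coefficients of a moving planar flock of constant density diverge. The lower bounds carry the powers predicted in Ref. \cite{CS}, and each of the three relations (\ref{relations}) holds as an inequality for any moving scaling limit. Of the one-parameter family of exponents left open in Ref. \cite{Chen}, only the part $z\le5/4$ is therefore possible.

Three questions remain. The first is to prove the reverse inequalities, which requires upper bounds on the spreading of the response. The second is to extend case (i) of Theorem \ref{theo_small} to all times. The third is to restore the pressure term of Refs. \cite{DM,DY}, for which the comparison principle is no longer available.

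\end{document}
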